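\documentclass[a4paper,oneside,11pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{ques}{Question}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\begin{document}

\title[Spanning forests and harmonic models]{Spanning forests as symbolic representations of nonexpansive algebraic actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The harmonic model of a finitely generated group is the compact group of harmonic functions modulo $1$ on a Cayley graph. The shift action on it is nonexpansive. We prove that, on every transient Cayley graph, the harmonic model with Haar measure is isomorphic to the wired uniform spanning forest. The isomorphism is an explicit series of homoclinic points whose coefficients are read off from the edges of the forest. This explains the known equality of the entropies of the two systems, and shows that these harmonic models are factors of Bernoulli shifts, whether or not the group is amenable.

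For the recurrent group $\ZZ^2$ we prove a weaker result: the harmonic model is a continuous factor of the domino shift, a shift of finite type with the same entropy.
\end{abstract}

\maketitle

\section{Introduction}

An expansive automorphism of a torus can be coded by summing translates of a homoclinic point with bounded integer coefficients. This idea of Vershik produces sofic covers of equal entropy (cf. \cite{KV}, \cite{S}), and was carried over to expansive $\ZZ^d$-actions in \cite{ES}. Lindenstrauss and Schmidt \cite{LS} asked how much of it survives without expansiveness. For an irreducible nonexpansive ergodic automorphism of a compact connected abelian group they showed that every continuous equivariant map from a mixing shift of finite type is constant \cite[Corollary 4.9]{LS}. They constructed measurable substitutes, but found that the natural candidate for a model, the beta-shift of a Salem number, yields only measures which are singular with respect to Haar measure \cite[Theorem 6.3]{LS}.

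The underlying problem is to find a natural symbolic system which a homoclinic series maps one-to-one onto a nonexpansive algebraic action with its Haar measure. Here we leave single automorphisms aside and solve this problem for the basic nonexpansive actions of larger groups.

Let $\Gamma$ be an infinite group, generated by a list $s_1,\dots,s_q$ of elements $\ne1$ in which every element occurs as often as its inverse. The Laplacian and the \emph{harmonic model} are defined by
$$
(Lw)(y)=qw(y)-\sum_{i=1}^qw(ys_i),\qquad X=\{x\in\TT^\Gamma:Lx=0\}.
$$
The group $\Gamma$ acts on $X$ by left translation and preserves the normalized Haar measure $\lambda$. The action is nonexpansive, since it fixes the circle of constant functions.

An element $\rho$ of $\Omega=\{1,\dots,q\}^\Gamma$ places at every vertex $y$ an arrow from $y$ to $ys_{\rho(y)}$. If simple random walk on the Cayley graph is transient, we write $G$ for the Green function of $L$, and $\mu$ for the law on $\Omega$ of the wired uniform spanning forest, oriented towards infinity (cf. Section \ref{s:forests}). By a theorem of Varopoulos, transience holds unless $\Gamma$ is virtually $\ZZ$ or $\ZZ^2$ (cf. \cite{Woess}).

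Burton and Pemantle \cite{BP} noticed that the spanning forest of $\ZZ^d$ has the entropy which Lind, Schmidt and Ward \cite{LSW} had found for $X$. The coincidence was studied further by R. Solomyak \cite{Sol}, and Bowen and Li \cite{BL} extended it to the sofic entropy of residually finite groups. Schmidt and Verbitskiy \cite{SV} constructed continuous entropy-preserving maps onto $X$ from the abelian sandpile model of $\ZZ^d$. These results do not provide an isomorphism. Our main theorem does.

\begin{theo}\label{t:main}
Suppose that $\Gamma$ is not virtually $\ZZ$ or $\ZZ^2$, and put $c_i=\mu\{\rho:\rho(1)\ge i\}$. For every $y\in\Gamma$ the series
\begin{equation}\label{eq:w}
w_\rho(y)=\sum_{y'\in\Gamma}\sum_{i=1}^q\bigl(1_{\{\rho(y')\ge i\}}-c_i\bigr)\bigl(G(y,y')-G(y,y's_i)\bigr)
\end{equation}
converges unconditionally in $L^2(\mu)$. The map $\xi(\rho)=w_\rho\pmod1$ is an isomorphism of the measure-preserving $\Gamma$-actions on $(\Omega,\mu)$ and $(X,\lambda)$.
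\end{theo}

The orientation can be recovered from the unoriented forest, so $(X,\lambda)$ is isomorphic to the wired spanning forest itself. The theorem gives information about both systems.

\begin{coro}\label{c:main}
Let $\Gamma$ be as in Theorem \ref{t:main}.
\begin{enumerate}
\item The action on $(X,\lambda)$ is a factor of a Bernoulli shift. If $\Gamma$ is amenable, it is isomorphic to a Bernoulli shift.
\item For $g\in\Gamma$, let $a_g(\rho)$ be the configuration left behind by a rotor walk started at $g$. Then $\xi\circ a_g=\xi+G(\cdot,g)\pmod1$ almost everywhere. Hence the maps $a_g$ generate an ergodic group of automorphisms of $(\Omega,\mu)$ with discrete spectrum.
\end{enumerate}
\end{coro}

For $\Gamma=\ZZ^d$ the harmonic model is Bernoulli by \cite{RS}, and an abstract isomorphism follows from Ornstein theory; what is new there is that the formula \eqref{eq:w} gives one. For general $\Gamma$ we are not aware of an earlier proof that the two actions are isomorphic at all, or of Corollary \ref{c:main} (1). The closest result is due to Hayes \cite{Hayes}, who obtained Bernoulli factor maps onto the analogues of $X$ for random walks whose steps are positive in a left-ordered group. That hypothesis excludes symmetric walks.

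We have not been able to prove a version of Theorem \ref{t:main} for $\ZZ^2$. There we obtain the following statement, which should be compared with \cite[Corollary 4.9]{LS}.

\begin{theo}\label{t:domino}
The harmonic model of $\ZZ^2$ with its standard generators is a continuous equivariant image of the shift of finite type of domino tilings of the plane, on which $\ZZ^2$ acts by even translations. The two actions have the same topological entropy.
\end{theo}

\begin{ques}
For $\Gamma=\ZZ^2$, do the differences $w_\rho(y)-w_\rho(1)$ define an isomorphism from the uniform spanning tree to the quotient of $X$ by the constants?
\end{ques}

The proof of Theorem \ref{t:main} uses the rotor walks of \cite{PDDK}. On a finite graph they make the sandpile group act simply transitively on spanning trees \cite{HLMPPW}; we recall this in Section \ref{s:finite}. On an infinite graph they preserve $\mu$ when the trees have one end, as Chan \cite{Chan} proved. In Section \ref{s:coding} we use a form of this fact to show that $\xi_*\mu=\lambda$.

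The main difficulty is injectivity, which is proved in Section \ref{s:injective}. Two forests with the same image differ by a signed flow without sources. By mass transport, the positive and negative parts of this flow never meet. We show that translating the common image by a suitable homoclinic point would force them to meet. The idea that discrepancies of opposite sign cannot coexist in a stationary coupling comes from the theory of exclusion processes \cite{Liggett}.

Throughout, $\delta_y$ is the indicator function of $\{y\}$, $\ZZ\Gamma$ is the group of finitely supported functions $z\colon\Gamma\to\ZZ$, and $\Sigma z=\sum_yz(y)$. Inequalities, minima $\wedge$ and maxima $\vee$ of functions are pointwise. Transience is assumed until the end of Section \ref{s:injective}.

\section{Homoclinic points and spanning forests}\label{s:forests}

Let $p_k$ be the $k$-step transition kernel of simple random walk, so that $G=q^{-1}\sum_kp_k$. Since $p_k(1,y)\le p_{2\lfloor k/2\rfloor}(1,1)$, the function $G(1,\cdot)$ vanishes at infinity. Thus $Gz\pmod1$ is a homoclinic point of $X$ for every $z\in\ZZ\Gamma$.

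\begin{lemm}\label{l:dense}
The group $\{Gz\pmod1:z\in\ZZ\Gamma\}$ is dense in $X$.
\end{lemm}

\begin{proof}
Every character of $X$ has the form $x\mapsto\sum_yk(y)x(y)$ with $k\in\ZZ\Gamma$. If it annihilates this group, then $Gk$ is integer-valued. As $Gk$ vanishes at infinity, it lies in $\ZZ\Gamma$. Hence $k=L(Gk)$ annihilates $X$.
\end{proof}

Fix finite sets $V_n\uparrow\Gamma$. Let $L_n$ be the matrix of $L$ restricted to $V_n\times V_n$, and let $G_n=L_n^{-1}$, extended by zero. Then $G_n\uparrow G$. For $m>n$ the Dirichlet energy of $G_m(y,\cdot)-G_n(y,\cdot)$ equals $G_m(y,y)-G_n(y,y)$. Therefore
\begin{equation}\label{eq:gradient}
\bigl(G_n(y,y')-G_n(y,y's_i)\bigr)_{y',i}\longrightarrow\bigl(G(y,y')-G(y,y's_i)\bigr)_{y',i}\quad\text{in }\ell^2.
\end{equation}

A configuration of arrows on $V_n$ is \emph{acyclic} if the arrows lead out of $V_n$ from every vertex. Let $\mu_n$ be the uniform measure on the acyclic configurations. We use the following known facts.
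\begin{enumerate}
\item[(W1)] The measures $\mu_n$ converge weakly to a measure $\mu$ on $\Omega$, the \emph{oriented wired spanning forest}. It is obtained from independent stacks of arrows by popping cycles. It is therefore a factor of a Bernoulli shift, and in particular invariant and ergodic \cite[Section 5]{BLPS}.
\item[(W2)] For $\mu$-a.e. $\rho$, every tree has one end. Equivalently, each vertex can be reached along arrows from only finitely many vertices (\cite[Theorem 10.1]{BLPS}, \cite{LMS}).
\end{enumerate}
The matrix-tree theorem and the mass-transport principle can be found in \cite{LP}.

\begin{lemm}\label{l:variance}
For every $n$ and every real function $a$ on $V_n\times\{1,\dots,q\}$,
$$
\Var_{\mu_n}\Bigl(\sum_ya(y,\rho(y))\Bigr)\le(1+2G(1,1))\sum_{y,i}a(y,i)^2.
$$
The same bound holds under $\mu$ for finitely supported $a$.
\end{lemm}

\begin{proof}
Let $A_b$ be the $V_n\times V_n$ matrix whose row $y$ is $\sum_ib(y,i)(\delta_y-\delta_{ys_i})$. The matrix-tree theorem states that $\det A_b=\sum_\rho\prod_yb(y,\rho(y))$, summed over acyclic $\rho$. Put $b=e^{\tau a}$ and differentiate $\log\det A_b$ twice at $\tau=0$. This shows that the variance equals
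$$
\tr(G_nA_{a^2})-\tr(G_nA_aG_nA_a).
$$
The first term is the mean of $\sum_ya(y,\rho(y))^2$, so it is at most $\sum a^2$.

Write $A_a=CB$, where row $(y,i)$ of $B$ is $\delta_y-\delta_{ys_i}$ and column $(y,i)$ of $C$ is $a(y,i)\delta_y$. As $B^\top B\le2L_n$, we have $\|BG_n^{1/2}\|^2\le2$. The second term thus has absolute value at most
$$
\|G_n^{1/2}A_aG_n^{1/2}\|_{HS}^2\le2\|G_n^{1/2}C\|_{HS}^2\le2G(1,1)\sum a^2,
$$
where $\|\cdot\|_{HS}$ is the Hilbert--Schmidt norm. The last assertion follows from (W1).
\end{proof}

We now allow the symbols to be arbitrary integers, and read the index of $s_j$ modulo $q$. Define $P_y\colon\ZZ\to\ZZ\Gamma$ by
$$
P_y(0)=0,\qquad P_y(j)-P_y(j-1)=\delta_y-\delta_{ys_j}.
$$
For a \emph{configuration} $t\in\ZZ^\Gamma$ we set
$$
v(t)=\sum_{y\in\Gamma}P_y(t(y))\in\ZZ^\Gamma.
$$
We call the increase of $t(y)$ from $j-1$ to $j$ a \emph{step} from $y$ to $ys_j$. If $t\le t'$, then $v(t')-v(t)$ is the outflow minus the inflow of the steps leading from $t$ to $t'$. The \emph{arrows} of $t$ are those of $t\bmod q\in\Omega$. The definition gives
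\begin{gather}
v(t+qh)=v(t)+Lh\quad\text{for }h\in\ZZ^\Gamma,\label{eq:turn}\\
v(t\wedge t')+v(t\vee t')=v(t)+v(t'),\label{eq:modular}\\
t\le t'\text{ and }t(y)=t'(y)\quad\Longrightarrow\quad v(t)(y)\ge v(t')(y).\label{eq:monotone}
\end{gather}
In particular,
\begin{equation}\label{eq:lattice}
v(t\wedge t')\ge v(t)\wedge v(t'),\qquad v(t\vee t')\le v(t)\vee v(t').
\end{equation}
For $t\in\ZZ^{V_n}$, let $v_n(t)$ be the restriction to $V_n$ of $\sum_{y\in V_n}P_y(t(y))$. The same formulas hold for $v_n$ and $L_n$. Moreover, $\Sigma v_n(t)$ is nondecreasing in $t$, because it counts the steps which leave $V_n$.

\begin{prop}\label{p:series}
The series \eqref{eq:w} converges unconditionally in $L^2(\mu)$, the map $\rho\mapsto w_\rho$ is equivariant, and $Lw_\rho=v(\rho)$. In particular, $\xi(\rho)\in X$ for $\mu$-a.e. $\rho$. If $w^E_\rho$ is the partial sum over $y'$ in a finite set $E$, and $w^{(n)}_\rho=G_nv_n(\rho)-\EE_{\mu_n}G_nv_n$, then
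\begin{equation}\label{eq:approx}
\lim_{E\uparrow\Gamma}\;\limsup_{n\to\infty}\,\bigl\|w^{(n)}_\rho(y)-w^E_\rho(y)\bigr\|_{L^2(\mu_n)}=0\quad\text{for every }y.
\end{equation}
\end{prop}

\begin{proof}
Convergence follows from Lemma \ref{l:variance} and the square-summability in \eqref{eq:gradient}. Since the convergence is unconditional, the sum is equivariant. Applying $L$ term by term gives
$$
Lw_\rho=v(\rho)-\sum_ic_i\sum_{y'}(\delta_{y'}-\delta_{y's_i})=v(\rho).
$$
Finally,
$$
G_nv_n(\rho)(y)=\sum_{y'\in V_n}\sum_{i\le\rho(y')}\bigl(G_n(y,y')-G_n(y,y's_i)\bigr),
$$
and the $\mu_n$-mean of $w^E_\rho(y)$ tends to $0$ by (W1). Hence \eqref{eq:approx} follows from Lemma \ref{l:variance} and \eqref{eq:gradient}.
\end{proof}

\section{A review of the finite case}\label{s:finite}

\begin{defi}
The \emph{walk} from $g$ in a configuration $t$ is the following process. A chip starts at $g$. Whenever it is at a vertex $y$, the value at $y$ is raised by $1$ and the chip moves along this step. In the \emph{backward walk} the value at $y$ is lowered by $1$, and the chip moves along the step which has been removed. The \emph{result} of a walk is the limiting configuration. In $V_n$ a walk stops when the chip leaves $V_n$.
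\end{defi}

The walk is the usual rotor walk. It leaves every finite set, since all neighbours of a vertex visited infinitely often are visited infinitely often. The substitution $t\mapsto-t-1$, $s_j\mapsto s_{-j}$ turns backward walks into walks and the arrows of $t+1$ into ordinary arrows, and it changes $v$ into $-v$ plus a fixed function. Every statement about walks therefore has a \emph{dual} statement about backward walks.

When the chip of the walk from $g$ is at $y$, the current configuration $\kappa$ satisfies
\begin{equation}\label{eq:chip}
v(\kappa)=v(t)+\delta_g-\delta_y.
\end{equation}
This gives the least action principle, in $\Gamma$ as well as in $V_n$.

\begin{lemm}\label{l:least}
If $\sigma\ge t$ and $v(\sigma)\ge v(t)+\delta_g$, then the result of the walk from $g$ in $t$ is at most $\sigma$.
\end{lemm}

\begin{proof}
Otherwise the chip is at some time at a vertex $y$ with $\kappa\le\sigma$ and $\kappa(y)=\sigma(y)$. Then $v(\kappa)(y)<v(\sigma)(y)$ by \eqref{eq:chip}, contrary to \eqref{eq:monotone}.
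\end{proof}

The next proposition reformulates the action of the sandpile group on spanning trees \cite{HLMPPW}. It does not use transience.

\begin{prop}\label{p:finite}
Let $b\in\ZZ^{V_n}$ and $g\in V_n$.
\begin{enumerate}
\item The set $\{t:v_n(t)\ge b\}$ has a least element $T_b$. It is the only solution of $v_n(t)=b$ with acyclic arrows. The map $b\mapsto T_b\bmod q$ induces a bijection from $\ZZ^{V_n}/L_n\ZZ^{V_n}$ to the acyclic elements of $\{1,\dots,q\}^{V_n}$.
\item The result of the walk from $g$ in $T_b$ is $T_{b+\delta_g}$.
\item Dually, $\{t:v_n(t)\le b\}$ has a greatest element $\bar T_b$, and $v_n(\bar T_b)=b$. The map $b\mapsto\bar T_b+1\bmod q$ induces a bijection as in \textup{(1)}, and the result of the backward walk from $g$ in $\bar T_b$ is $\bar T_{b-\delta_g}$.
\item $\bar T_b(g)=T_{b+\delta_g}(g)-1$.
\end{enumerate}
\end{prop}

\begin{proof}
The set in (1) is nonempty and bounded below, by \eqref{eq:turn} and $G_n\ge0$. It is closed under minima by \eqref{eq:lattice}, so it has a least element. If $v_n(T_b)(y)>b(y)$, we could lower $T_b(y)$. If the arrows of $T_b$ had a cycle, we could subtract its indicator function. Hence $T_b$ is an acyclic solution.

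Let $t$ be any solution. The steps from $T_b$ to $t$ have equal inflow and outflow at each vertex of $V_n$, so none of them leaves $V_n$. Thus the arrows of $t$ map the set $\{t>T_b\}$ into itself. If they are acyclic, this set is empty. The bijection now follows from \eqref{eq:turn}.

The result in (2) solves $v_n(t)=b+\delta_g$, and is at most $T_{b+\delta_g}$ by Lemma \ref{l:least}. This proves (2), and (3) is dual.

Just before its last departure from $g$, the walk in (2) is in a configuration with $v_n=b$. This gives the inequality $\ge$ in (4). If it were strict, \eqref{eq:monotone} would give $v_n(\bar T_b\wedge T_{b+\delta_g})\ge b+\delta_g$, and hence $T_{b+\delta_g}\le\bar T_b$. This contradicts the monotonicity of $\Sigma v_n$.
\end{proof}

To pass to the limit we need to know that walks do not return from far away. The following lemma is a form of the result of \cite{Chan}. We write $B_R$ for the ball of radius $R$ about $1$.

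\begin{lemm}\label{l:return}
For all $g,y\in\Gamma$,
$$
\lim_{R\to\infty}\limsup_{n\to\infty}\mu_n\{\rho:\text{the walk from $g$ in $\rho$ visits $y$ after leaving }B_R\}=0.
$$
\end{lemm}

\begin{proof}
To each such $\rho$ assign the arrows $\omega$ at the first such visit. By \eqref{eq:chip} and \eqref{eq:turn}, $\omega$ determines $v_n(\rho)$ modulo $L_n\ZZ^{V_n}$. So $\rho\mapsto\omega$ is injective, by Proposition \ref{p:finite} (1).

Let $U$ be the set of vertices from which the arrows of $\omega$ lead to $y$, including $y$. The arrow at a visited vertex records the last exit from it. Hence $U$ contains all visited vertices, one of which lies outside $B_R$. From every vertex not in $U$ the arrows lead out of $V_n$.

Fix a geodesic $y=y_0,\dots,y_r$. By the matrix-tree theorem for cofactors, the number of possible $\omega$ with $y_r\in U$ is at most $qG_n(y_r,y)\det L_n$. For any other $\omega$, let $y_k$ be the first vertex of the geodesic outside $U$, and redirect the arrows at $y_0,\dots,y_{k-1}$ along the geodesic. The new configuration is acyclic, and its arrows lead from all of $U$ to $y_{k-1}$. This operation is at most $q^r$-to-one. The probability in question is therefore at most
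$$
qG(y_r,y)+q^r\mu_n\{\text{the arrows lead from outside $B_R$ to }\{y_0,\dots,y_r\}\}.
$$
The last event depends on finitely many arrows. Let $n\to\infty$, then $R\to\infty$ using (W2), and finally $r\to\infty$.
\end{proof}

\section{Coding in the transient case}\label{s:coding}

\begin{prop}\label{p:family}
There are random configurations $t_z,\bar t_z$, $z\in\ZZ\Gamma$, on a common probability space, with the following properties. Write $t_z=\rho_z+qh_z$ with $\rho_z\in\Omega$, and put $\rho=\rho_0$.
\begin{enumerate}
\item Each $\rho_z$ has law $\mu$, $t_0=\rho$, and $v(t_z)=v(\bar t_z)=v(\rho)+z$.
\item The result of the walk from $g$ in $t_z$ is $t_{z+\delta_g}$. The result of the backward walk from $g$ in $\bar t_z$ is $\bar t_{z-\delta_g}$.
\item $\bar t_z(y)=t_{z+\delta_y}(y)-1$, and $0\le\bar t_z(y)-t_z(y)$ is integrable.
\item $w_{\rho_z}+h_z=w_\rho+Gz$.
\end{enumerate}
\end{prop}

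\begin{proof}
Take $\rho$ with law $\mu_n$. For $z$ supported in $V_n$ put $t_z=T_{v_n(\rho)+z}$ and $\bar t_z=\bar T_{v_n(\rho)+z}$. By Proposition \ref{p:finite}, both $\rho_z$ and $\bar t_z+1\bmod q$ have law $\mu_n$. By \eqref{eq:turn},
\begin{equation}\label{eq:finiteshift}
w^{(n)}_{\rho_z}+h_z=w^{(n)}_\rho+G_nz.
\end{equation}
It follows that the nonnegative variable $t_{z+\delta_g}(y)-t_z(y)$ has mean $qG_n(y,g)\le qG(y,g)$. So all the variables $t_z(y)$ and $\bar t_z(y)$ are tight, and we may pass to a subsequence along which their joint law converges. Properties (1) and (3) hold in the limit, the integrability by Fatou's lemma.

Let $N^R(y)$ be the number of steps from $y$ made by the walk from $g$ in $t_z$ before it leaves $B_R$. This is a function of finitely many coordinates of $t_z$. By Lemma \ref{l:return}, the limiting probability that $N^R(y)\ne t_{z+\delta_g}(y)-t_z(y)$ tends to $0$ as $R\to\infty$. This proves the first half of (2). The second half follows in the same way from the dual of Lemma \ref{l:return}.

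To obtain (4), replace $w^{(n)}$ by $w^E$ in \eqref{eq:finiteshift}, let $n\to\infty$, and then let $E\uparrow\Gamma$. The error tends to $0$ in $L^2$ by \eqref{eq:approx}.
\end{proof}

\begin{coro}\label{c:haar}
We have $\xi(\rho_z)=\xi(\rho)+Gz\pmod1$ for every $z\in\ZZ\Gamma$, and $\xi_*\mu=\lambda$.
\end{coro}

\begin{proof}
The first assertion is Proposition \ref{p:family} (4). It shows that $\xi_*\mu$ is invariant under translation by the dense subgroup in Lemma \ref{l:dense}.
\end{proof}

\section{Injectivity of the coding}\label{s:injective}

For the proof of Theorem \ref{t:main} we need three more lemmas. The first two concern a fixed realization of the family in Proposition \ref{p:family}. By (2) and (3) there, $t_z$ and $\bar t_z$ are nondecreasing in $z$, and $t_{z+\delta_y}(y)\ge t_z(y)+1$.

\begin{defi}
The \emph{excess} of a configuration $\sigma$ is $e(\sigma)=v(\sigma)-v(\rho)$. We call $\sigma$ \emph{admissible} if $t_z\le\sigma\le\bar t_{z'}$ for some $z,z'\in\ZZ\Gamma$.
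\end{defi}

Admissibility is not affected by changing finitely many values of $\sigma$.

\begin{lemm}\label{l:compare}
Let $\sigma$ be admissible and $z\in\ZZ\Gamma$. If $e(\sigma)\ge z$, then $\sigma\ge t_z$. If $e(\sigma)\le z$, then $\sigma\le\bar t_z$.
\end{lemm}

\begin{proof}
Choose $z_0\le z$ with $t_{z_0}\le\sigma$. Pass from $z_0$ to $z$ by adding point masses, and apply Lemma \ref{l:least} and Proposition \ref{p:family} (2) each time. The second assertion is dual.
\end{proof}

The next lemma says that no flow can arrive from infinity between two admissible configurations.

\begin{lemm}\label{l:flux}
Let $\sigma\le\tilde\sigma$ be admissible, and suppose that $e(\sigma)\ge z$ and $e(\tilde\sigma)\le\tilde z$ with $z,\tilde z\in\ZZ\Gamma$. Then $\Sigma z\le\Sigma\tilde z$.
\end{lemm}

\begin{proof}
By Lemma \ref{l:compare}, $t_z\le\bar t_{\tilde z}$. Let $F$ be a finite set containing the supports of $z$ and $\tilde z$. Starting from $t_z$, raise the values on $F$ to those of $\bar t_{\tilde z}$, and put a chip at the end of each of these finitely many steps. Let the chips walk one after another, each until it is in $F$, or forever if this does not happen.

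The proof of Lemma \ref{l:least}, applied at vertices outside $F$, shows that the configuration never exceeds $\bar t_{\tilde z}$. The result $\kappa$ is thus admissible, and agrees with $\bar t_{\tilde z}$ on $F$. Its excess is supported in $F$, and $\Sigma e(\kappa)-\Sigma z$ is the number of chips which walk forever. Moreover, $e(\kappa)\ge\tilde z$ by \eqref{eq:monotone}.

If $\Sigma z>\Sigma\tilde z$, it follows that $e(\kappa)\ge\tilde z+\delta_y$ for some $y$. Lemma \ref{l:compare} then gives $t_{\tilde z+\delta_y}\le\kappa\le\bar t_{\tilde z}$. At the vertex $y$ this contradicts Proposition \ref{p:family} (3).
\end{proof}

\begin{lemm}\label{l:transport}
Let $\sigma,\sigma'$ be random configurations with $v(\sigma)=v(\sigma')$. Suppose that the joint law of $\sigma\bmod q$ and $\sigma'-\sigma$ is $\Gamma$-invariant, and that $\sigma'(1)-\sigma(1)$ is integrable. Then $v(\sigma\wedge\sigma')=v(\sigma)$ almost surely.
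\end{lemm}

\begin{proof}
The steps from $\sigma\wedge\sigma'$ to $\sigma$ form an invariant random flow with integrable outflow. By the mass-transport principle, its expected inflow and outflow at a vertex are equal. So $v(\sigma)-v(\sigma\wedge\sigma')$ has mean zero at every vertex. It is nonpositive by \eqref{eq:lattice}, and therefore vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
By Proposition \ref{p:series} and Corollary \ref{c:haar}, $\xi$ is a factor map onto $(X,\lambda)$. Let $\mu=\int\mu_x\,d\lambda(x)$ be the disintegration over $\xi$, and let $J=\int\mu_x\times\mu_x\,d\lambda(x)$. This measure is $\Gamma$-invariant. We have to show that it is concentrated on the diagonal.

\smallskip
\emph{Step 1. Two families with the same image.}
Take two copies of the family in Proposition \ref{p:family} which have the same $x=\xi(\rho)=\xi(\rho')$ and are conditionally independent given $x$. Primes refer to the second copy. Given $x$, the configurations $\rho_z$ and $\rho'_z$ are independent with law $\mu_{x+Gz}$, by Corollary \ref{c:haar}. Hence $(\rho_z,\rho'_z)$ has law $J$ for every $z$.

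The function $h=w_{\rho'}-w_\rho$ is integer-valued. Subtract $qh$ from all $t'_z$ and $\bar t'_z$, without changing the notation. This does not affect arrows or walks. Since $Lh=v(\rho')-v(\rho)$, we now have $v(t'_z)=v(\bar t'_z)=v(\rho)+z$. So the excess $e$ is the same function for both families, and Lemmas \ref{l:compare} and \ref{l:flux} apply to each of them.

Put $\phi(\rho)=\rho-qw_\rho$. Proposition \ref{p:family} (4) gives
$$
t'_z-t_z=\phi(\rho'_z)-\phi(\rho_z).
$$
By parts (2) and (3) of that proposition, $\bar t_z-t_z$ is an integrable equivariant function of $\rho_z$, and likewise for the second family. Lemma \ref{l:transport} therefore applies to $(t_0,t'_0)$ and to every pair $(\bar t_z,\bar t'_z)$. Almost surely,
\begin{equation}\label{eq:coherent}
e(t_0\wedge t'_0)=0\quad\text{and}\quad e(\bar t_z\wedge\bar t'_z)=z\quad\text{for every }z\in\ZZ\Gamma.
\end{equation}

Let $D=t'_0-t_0=\phi(\rho')-\phi(\rho)$. The event $I=\{D\ge0\}$ is invariant. As $\mu$ is ergodic, $I$ is independent of $\rho$ and also of $\rho'$. Thus $\EE[D(y)1_I]=0$ for every $y$, and $D=0$ almost surely on $I$. The same argument applies to $\{D\le0\}$. So, almost surely, either $D=0$, in which case $\rho=\rho'$, or $D$ takes both signs.

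Fix a realization in which \eqref{eq:coherent} holds and $D$ takes both signs. We shall derive a contradiction. Put $\theta=t_0\wedge t'_0$, and choose a shortest path $p=y_0,\dots,y_k=p'$ from $\{D>0\}$ to $\{D<0\}$. Then $D(y_i)=0$ for $0<i<k$.

\smallskip
\emph{Step 2. Making the two configurations agree on the path.}
Consider all configurations $\kappa$ with
$$
\kappa\le t'_0,\qquad\kappa(p)\le\theta(p),\qquad e(\kappa)(y)\le0\ \text{ for }y\ne p.
$$
This set is closed under maxima by \eqref{eq:lattice}, and under increasing limits. It contains $\theta$, and it contains $t'_{-M\delta_p}$ for large $M$. Its greatest element $\sigma'$ is therefore admissible for the second family, and satisfies $\theta\le\sigma'\le t'_0$ and $\sigma'(p)=\theta(p)$.

If $e(\sigma')(y)<0$ at some $y\ne p$, then $\sigma'(y)<t'_0(y)$ by \eqref{eq:monotone}, and $\sigma'+\delta_y$ would belong to the set. So $e(\sigma')$ vanishes off $p$. Comparison with $\theta$ in \eqref{eq:monotone} gives $e(\sigma')(p)\le0$. Equality would imply $\sigma'\ge t'_0$ by Lemma \ref{l:compare}, which is false at $p$. Hence
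$$
e(\sigma')=-j'\delta_p\quad\text{with }j'\ge1.
$$
Symmetrically, there is a configuration $\sigma$, admissible for the first family, with $\theta\le\sigma\le t_0$, $\sigma(p')=\theta(p')$ and
$$
e(\sigma)=-j\delta_{p'}\quad\text{with }j\ge1.
$$
We have $\sigma\wedge\sigma'=\theta$. The three configurations $\sigma$, $\sigma'$ and $\theta$ agree at $y_0,\dots,y_k$.

\smallskip
\emph{Step 3. Moving a unit of deficit from $p$ to $p'$.}
Choose $u\in\ZZ\Gamma$, supported on $Y=\{y_0,\dots,y_{k-1}\}$, such that in $\theta+u$ the next step from $y_i$ leads to $y_{i+1}$ for every $i<k$. Adding $u$ changes the excess of $\theta$, $\sigma$ and $\sigma'$ by the same $z\in\ZZ\Gamma$, and $\Sigma z=0$. Put
$$
\theta_1=\theta+u,\qquad\sigma_1=\sigma+u,\qquad\sigma'_1=\sigma'+u+1_Y,\qquad r=z-\delta_{p'}.
$$
The additional steps in $\sigma'_1$ run along the path and add $\delta_p-\delta_{p'}$ to the excess. Therefore
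$$
\sigma_1\wedge\sigma'_1=\theta_1,\qquad e(\theta_1)=z,\qquad e(\sigma_1)\le r,\qquad e(\sigma'_1)\le r,\qquad\Sigma r=-1.
$$
The configurations $\sigma_1$ and $\sigma'_1$ are admissible for their respective families, and their excesses have finite support. Lemma \ref{l:compare} gives $\sigma_1\le\bar t_r$ and $\sigma'_1\le\bar t'_r$.

\smallskip
\emph{Step 4. The contradiction.}
Put
$$
\Theta=\bar t_r\wedge\bar t'_r,\qquad\kappa=\sigma_1\wedge\bar t'_r=\sigma_1\wedge\Theta.
$$
Then $e(\Theta)=r$ by \eqref{eq:coherent}. By \eqref{eq:lattice}, $e(\kappa)$ is nonnegative off a finite set, so $m=\sum_ye(\kappa)(y)$ is defined in $\ZZ\cup\{+\infty\}$.

Suppose that $m<0$. Then $e(\kappa)$ has finite support. The configuration $\sigma'_1\vee\kappa$ lies between $\sigma'_1$ and $\bar t'_r$, so it is admissible for the second family. Since $\sigma'_1\wedge\kappa=\theta_1$, equation \eqref{eq:modular} gives
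$$
e(\sigma'_1\vee\kappa)=e(\sigma'_1)+e(\kappa)-z.
$$
The sum of this function is $\Sigma e(\sigma'_1)+m<\Sigma e(\sigma'_1)$, contrary to Lemma \ref{l:flux}.

Suppose that $m\ge0$. Choose $z'\in\ZZ\Gamma$ with $z'\le e(\kappa)$ and $\Sigma z'\ge0$. The configuration $\sigma_1\vee\Theta$ lies between $\sigma_1$ and $\bar t_r$, so it is admissible for the first family. By \eqref{eq:modular},
$$
e(\sigma_1\vee\Theta)=e(\sigma_1)+r-e(\kappa)\le e(\sigma_1)+r-z'.
$$
The sum of the right side is at most $\Sigma e(\sigma_1)-1$, again contrary to Lemma \ref{l:flux}.

Hence $\rho=\rho'$ almost surely. Almost every $\mu_x$ is thus a point mass, and $\xi$ is an isomorphism.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
Part (1) follows from Theorem \ref{t:main}, (W1), and the theorem of Ornstein and Weiss \cite{OW} that factors of Bernoulli shifts over amenable groups are Bernoulli. For (2), note that $a_g(\rho)=\rho_{\delta_g}$ by Proposition \ref{p:family} (2). By Corollary \ref{c:haar} and Lemma \ref{l:dense}, the isomorphism $\xi$ turns the maps $a_g$ into translations which generate a dense subgroup of $X$.
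\end{proof}

\section{The domino shift and the harmonic model of $\ZZ^2$}

In this section $\Gamma=\ZZ^2$, $q=4$ and $V_n=[-n,n]^2\cap\ZZ^2$. We regard a domino tiling as a perfect matching of the grid $(\frac12\ZZ)^2$. It matches each $y\in\ZZ^2$ with the midpoint of an edge at $y$, and so determines an element of $\Omega$ continuously and equivariantly.

By Temperley's bijection \cite{KPW}, every acyclic configuration on $V_n$ arises in this way from a perfect matching of a square in $(\frac12\ZZ)^2$ with one corner removed. Hence every limit of acyclic configurations on the sets $V_n$ comes from a domino tiling of the plane. The map below is the smoothed Green function of Schmidt and Verbitskiy \cite{SV}, applied to $v(\rho)$ in place of a sandpile.

\begin{proof}[Proof of Theorem \ref{t:domino}]
Let $\nabla$ be the difference operator in the first coordinate. The function
$$
(e^{i\vartheta_1}-1)^6/(4-2\cos\vartheta_1-2\cos\vartheta_2)
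$$
is of class $C^3$ on the torus. Its Fourier coefficients give a function $\gamma\colon\ZZ^2\to\mathbb{R}$ with $L\gamma=\nabla^6\delta_0$ and $\gamma(y)=O(|y|^{-3})$. The formula
$$
\eta(\rho)=\gamma*v(\rho)\pmod1
$$
therefore defines a continuous equivariant map $\eta\colon\Omega\to X$. We show that every $x\in X$ is the image of a configuration coming from a domino tiling.

The dual of $X$ is $\ZZ[u_1^{\pm1},u_2^{\pm1}]/(f)$, where $f=4-u_1-u_1^{-1}-u_2-u_2^{-1}$. Since the prime $u_1-1$ does not divide $f$, the map $\nabla^6\colon X\to X$ is surjective. Choose $w\in[0,1)^{\ZZ^2}$ such that $b=Lw$ is integer-valued and $\nabla^6w=x\pmod1$.

By Proposition \ref{p:finite} (1), there are acyclic configurations $\rho_n\in\{1,\dots,4\}^{V_n}$ and $h_n\in\ZZ^{V_n}$ with $v_n(\rho_n)+L_nh_n=b$ on $V_n$. Both $b$ and $v_n(\rho_n)$ are uniformly bounded. So $|h_n|$ is at most a constant times the expected exit time of simple random walk from $V_n$, which is $O(n)$ on the boundary of $V_n$. Extending functions on $V_n$ by zero, we obtain
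$$
v_n(\rho_n)=1_{V_n}b-Lh_n+e_n,
$$
where $e_n$ has size $O(n)$ and is supported on the $O(n)$ outer neighbours of $V_n$.

Now convolve with $\gamma$. The function $\gamma*Lh_n=\nabla^6h_n$ is integer-valued. At each fixed vertex, $\gamma*e_n=O(1/n)$ and $\gamma*(1_{V_n}b)\to\nabla^6w$. Hence $\eta(\rho)=x$ for every limit point $\rho$ of $(\rho_n)$, and $\rho$ comes from a domino tiling.

The entropy of $X$ is the logarithmic Mahler measure of $f$ \cite{LSW}, which equals $4/\pi$ times Catalan's constant. This is also the entropy of the domino shift per four sites (\cite{Kast}, \cite{BP}).
\end{proof}

\end{document}
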